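\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{note}[theorem]{Note}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\vol}{\operatorname{vol}}

\title[Number of real roots of a circuit]
{A singly exponential bound on the number of real roots for circuits with monomial inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a polynomial in one variable obtained by $s$ additions, subtractions
and multiplications from monomials of arbitrary degrees with arbitrary
coefficients, we prove that the number of real roots is at most
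$s^{O(s)}$. The rule of Descartes and the bounds of Grigoriev, Risler and
Khovanskii give $2^{O(s^2)}$ here. The new bound is sharp up to the
factor $\log s$ in the exponent, and up to the same factor it agrees with
the count for tropical circuits. We also show that, whatever cancellations
occur, the tropicalization of such a polynomial in any number of variables
has at most $s^{O(s)}$ essential monomials.
\end{abstract}
\maketitle
\tableofcontents

{\bf AMS classification}: 14P05, 14T05, 68Q17

\section{Introduction}
Let a nonzero polynomial $F\in\R[X]$ be computed by an arithmetic circuit
of size $s$ whose inputs are monomials $cX^a$. Nothing is assumed about
the coefficients $c$ or the degrees $a$. Our aim is to estimate the number
$N$ of real roots of $F$ in terms of $s$ alone. We prove
(Corollary~\ref{main-cor}) that
\begin{equation}\label{main-bound}
N\le s^{Cs}
\end{equation}
for an absolute constant $C$. The same holds for the positive roots,
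counted with multiplicities, when the degrees are real and the coefficients
are complex (Theorem~\ref{main}). Hence a polynomial with $N$ real roots
requires $\Omega(\log N/\log\log N)$ operations even if all monomials are
given for free. An example in Section~\ref{s-lower} has $N=2^{\Omega(s)}$.

In tropical algebra such a statement is easy. A tropical circuit is linear
on the convex set where a prescribed argument attains the minimum in each
gate, so it has at most $2^s$ linear pieces. Counting the patterns of
minima also underlies the bounds of Davydow and Grigoriev \cite{DG} on the
number of connected components of tropical prevarieties (see \cite{GV} for
Betti numbers and for the sparse case). For real polynomials all
the general bounds known to us which are free of degrees have a square in the
exponent. Our $F$ can have $2^{\Omega(s^2)}$ changes of sign in its
coefficients, so the rule of Descartes gives no better estimate. Borodin and Cook
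\cite{BC} showed that $N$ is bounded in terms of the number $s$ of
additions, and Grigoriev \cite{Gr} and Risler \cite{Ri} obtained
$2^{O(s^2)}$ from the theory of fewnomials \cite{Kh}. The square is still
present in the refinements \cite{BS}, \cite{WW} of Khovanskii's theorem.
For rational and $p$-adic roots see Rojas \cite{Ro}. Sums of products of
sparse polynomials were studied in \cite{KPT}, and the polynomial bound
conjectured for them has been disproved in \cite{Tau}.

Note that in (\ref{main-bound}) only the powers of the variable are free,
and the products of intermediate results are counted. We have not been able
to remove the square when all multiplications are free, as in \cite{Gr},
\cite{Ri}, nor for general fewnomial systems.

The difficulty lies in cancellations. After the substitution of monomials
the leading terms of the circuit can cancel, exactly or to an arbitrarily
high precision. Our main tool (Theorem~\ref{division} in
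Section~\ref{s-growth}) is a singly exponential growth estimate which is not
affected by this. For the multiplicity at one point such estimates are due
to Gabrielov \cite{Ga}. For the zeros in a disc the uniform bound of
Novikov and Yakovenko \cite{NY} is a tower of exponentials, while the
estimates of \cite{Bi}, \cite{BSa} depend on the trajectory. The use of the
ideal of Taylor coefficients goes back to Bautin (see \cite{FY}).

In Section~\ref{s-dominant} we find $s^{O(s)}$ monomials of the circuit
which account for every term that can dominate after any substitution
(Theorem~\ref{dominant}). This gives a degree-free bound on the number of
connected components of the corresponding tropical prevarieties
(Corollary~\ref{tropical}). In Section~\ref{s-slopes} we show that the same
monomials control the growth of $F$ where no term dominates
(Theorem~\ref{slopes}). The idea there, that a cancellation along a subtorus
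must persist along a larger subtorus of small degree, comes from the theory
of anomalous intersections \cite{BMZ}.

In Section~\ref{s-bounded} we count the roots in a bounded range.
Section~\ref{s-scales} reduces the general case to this one, by splitting
the vector of degrees into scales in the spirit of \cite{FT}, and completes
the proof of (\ref{main-bound}).

\section{Circuits and exponential sums}
\begin{definition}
A \emph{circuit of size $s$} is a sequence of $s$ polynomials, each of
which is a variable, or $1$, or the sum, difference or product of two
earlier ones. Its members are called \emph{gates}, and it
\emph{computes} the last one.
\end{definition}

We fix a nonzero $G\in\Z[u_1,\dots,u_t]$, $t\le s$, computed by a circuit of
size $s\ge2$, and denote by $A\subset\Z^t$ its support. The degree of $G$ is
at most $2^s$, and the sum of the absolute values of its coefficients is at
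most $2^{2^s}$. For $u\in(\C^*)^t$ and $a\in\R^t$ we study the function
$$f(z)=G(ue^{az})=G(u_1e^{a_1z},\dots,u_te^{a_tz}).$$
Constant inputs correspond to $a_i=0$. We write $|\cdot|$ for the maximum
norm, $\|\cdot\|$ for the euclidean norm, and
$\partial_v=\sum v_iu_i\,\partial/\partial u_i$.

\begin{note}
The letter $M$ stands for a quantity of the form $s^{O(s)}$, and $B$ for a
quantity of the form $2^{s^{O(1)}}$. Both depend only on $s$ and may change
from one occurrence to the next, unless they carry an index. Thus $M\le B$
and $B^M\le e^M$. We can afford to lose factors $B$ and $e^M$ in the size of
a function, but only factors $M$ in the number of roots.
\end{note}

We will let $u$ and $a$ vary. Let $x=(u,a,w)\in\C^k$, $k=O(s)$, where $w$
is a vector of extra parameters. The derivation $D=\partial_a$ of $\C[x]$
generates the flow $\Phi_z(u,a,w)=(ue^{az},a,w)$. A nonzero polynomial
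$P\in\Z[x]$ is \emph{small} if it has a circuit of size $O(s)$. We put
$$P_x(z)=P(\Phi_zx)=\sum_{j\ge0} D^jP(x)z^j/j!.$$

\begin{lemma}\label{relation}
Let $P$ be small and let $\sigma$ be a new variable.
\begin{enumerate}
\item For $j\le k$, $D^jP$ is a polynomial of degree $s^{O(1)}$ in the
variables and the gates of $P$.
\item Let $\zeta=(\zeta_1,\dots,\zeta_{k+1})$ be chosen among the $x_i$ and
the $D^jP/\sigma$, $j\le k$. Then $H(\sigma,\zeta)=0$ for an integer
polynomial $H$ of degree at most $M$, with coefficients at most $e^M$ and
with $H(0,\cdot)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Leibniz rule and induction, $D$ sends each gate to a polynomial of
degree $O(s)$ in the variables and gates. This gives (1).

The variables, the gates and $\sigma^{\pm1}$ parametrize an irreducible
variety of dimension $k+1$. It is cut out by equations of degree at most $2$,
so its degree is $2^{O(s)}$. The polynomials of degree at most $T$ on it
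form a space of dimension at most $2^{O(s)}\binom{T+k+1}{k+1}$
\cite{Ch}. By (1), the $\binom{T+k+2}{k+2}$ monomials of degree at most $T$ in
$\sigma,\zeta$ span a space of dimension at most $M\binom{T+k+1}{k+1}$. For
a suitable $T\le M$ this is at most half of their number. As Laurent
polynomials in $x,\sigma$ they have integer coefficients at most $e^M$.
Siegel's lemma gives a relation with coefficients at most $e^M$, and we
divide it by a power of $\sigma$.
\end{proof}

\begin{definition}
The \emph{maximal term} of an entire function $g=\sum g_jz^j$ is
$\mu(g,r)=\max_j|g_j|r^j$. The \emph{central index} $\nu(g,r)$ is the largest
$j$ attaining this maximum, and $\nu(0,r)=0$.
\end{definition}

The index is nondecreasing in $r$. For $r\le R$ we have
\begin{equation}\label{maxterm}
\begin{gathered}
\mu(g,r)\le\max_{|z|\le r}|g|\le2\mu(g,2r),\\
\mu(g,R)\le(R/r)^{\nu(g,R)}\mu(g,r).
\end{gathered}
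\end{equation}

\begin{lemma}\label{basic}
Let $g\ne0$ and $N\ge1$.
\begin{enumerate}
\item If $\nu(g,100r)\le N$, then on the disc $|z|\le5r$
$$g(z)=\mu(g,r)\,e^{h(z)}\prod_i\frac{z-z_i}{r},$$
where $|\operatorname{Re}h|=O(N)$ and the product is over $O(N)$ zeros of
$g$ with $|z_i|\le13r$.
\item If $g$ is a combination of $N$ functions $e^{\lambda z}$ with
$|\lambda|\le\omega$, and $2N\omega r\le1$, then $\nu(g,r)<N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (\ref{maxterm}), $|g(z_0)|\ge\mu(g,r)$ for some $|z_0|\le r$, and
$|g|\le e^{O(N)}\mu(g,r)$ for $|z-z_0|\le49r$. By Jensen's formula there
are $O(N)$ zeros with $|z-z_0|\le12r$. Divide them out, and apply the maximum
principle and Harnack's inequality.

(2) The linear differential equation of order $N$ for $g$ shows that
$\beta_j=|g_j|r^j$ satisfies $\beta_j\le\sum_{i=1}^N(N\omega r)^i\beta_{j-i}$
for $j\ge N$.
\end{proof}

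\begin{lemma}\label{wronskian}
Let $g_1,\dots,g_l$ be holomorphic in the disc $|z-z_0|<\delta\le1$. Assume
that the Wronskians $W_i=W(g_1,\dots,g_i)$ have no zeros there and
$|W_i'/W_i|\le1/\delta$. Then each linear combination $g$ of the $g_i$
satisfies $|g|\le(2l)^{O(l)}\max_{j<l}|g^{(j)}(z_0)|$ in this disc.
\end{lemma}
\begin{proof}
By rescaling we can assume $\delta=1$. Put $W_0=1$, $h_0=g$ and
$h_i=W(g_1,\dots,g_i,g)/W_i$. By the Frobenius factorization,
$h_i=h_{i-1}'-\phi_ih_{i-1}$ with $\phi_i=(\log(W_i/W_{i-1}))'$, and
$|\phi_i|\le2$. Cauchy's estimates for $\phi_i$ give the required bound for
the numbers $h_i(z_0)$, $i<l$. Now $h_l=0$, and integration along radii gives
$\sup|h_{i-1}|\le e^2(|h_{i-1}(z_0)|+\sup|h_i|)$.
\end{proof}

We will also use the following known facts. In (F1) and (F2) a
semialgebraic set is given by $s^{O(1)}$ polynomials in $O(s)$ variables
with arbitrary real coefficients. For both see \cite{BPR}.
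\begin{itemize}
\item[(F1)] If the degrees are $s^{O(1)}$, the set has at most $M$ connected
components. Two points of one component are joined in it by a path made of
at most $B$ algebraic arcs of degree at most $B$.
\item[(F2)] If the degrees are at most $B$, a linear projection of the set is
given by at most $B$ polynomials of degree at most $B$.
\item[(F3)] Let $Y$ be an analytic subset of pure dimension $m$ of the unit
ball centered at a smooth point $p\in Y$. Let $h$ be bounded and
holomorphic outside a nowhere dense analytic subset of $Y$ which does not contain $p$. Then
$\int_Y|h|^2\ge|h(p)|^2\pi^m/m!$.
\end{itemize}
Fact (F3) is the monotonicity of the Lelong ratios of a positive current $T$
with $dd^cT\ge0$ \cite{Sk}, applied to $T=|h|^2[Y]$.

\section{Uniform growth estimates}\label{s-growth}
The next theorem says that a function which is bounded by some multiple of
the size of $P_x$ is bounded by an explicit multiple of it.

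\begin{theorem}\label{division}
For a small $P$ there is $r_0$, $e^{-M}\le r_0\le1/2$, with the following
properties.
\begin{enumerate}
\item $\nu(P_x,100r_0)\le M$ for all $|x|\le2$.
\item Let $|x^0|\le1$ and $0<\rho\le1$. Let $F$ be holomorphic in the ball
$\|x-x^0\|<\rho$, with $|F|\le1$ and $|F|\le c\,\mu(P_x,r_0)$ for some
$c<\infty$. Then
$$|F(x^0)|\le(2/\rho)^M\mu(P_{x^0},r_0).$$
\end{enumerate}
\end{theorem}

Let $N_0\le B$ bound the number of monomials of $P$. We first prove a weaker
form of (2), in which the central index appears on the right. It will then
improve itself.

\begin{lemma}\label{key}
There are $K\le B$ and $M_0$ with the following property. Let $r\le1/2$,
$\rho\le1$ and $1\le N\le N_0$. Suppose that the ball $\|x-x^0\|<\rho$ lies in
$\{|x|\le4\}$, and that in this ball $\nu(P_x,Kr)\le N$, $F$ is holomorphic,
$|F|\le1$ and $|F|\le c\,\mu(P_x,r)$. Then
$$|F(x^0)|\le\big(e^N/(r\rho)\big)^{M_0}\mu(P_{x^0},r).$$
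\end{lemma}
\begin{proof}
We can assume $F(x^0)\ne0$. Put $\theta(x)=|F(x)|/\mu(P_x,r)$ where $P_x\ne0$.

(1) \emph{Choice of a center.} Let $d(x)$ be the distance to the boundary of
the ball, and let $L\ge1$. Choose $x^1$ at which $\theta d^L$ is at least
half of its supremum. Put $\theta_1=\theta(x^1)$ and $\rho_1=d(x^1)/(2L)$.
Then $\theta\le4\theta_1$ for $\|x-x^1\|<\rho_1$. From this we will deduce
\begin{equation}\label{center}
\theta_1\le\big(e^N/(r\rho_1)\big)^{M}
\end{equation}
with $M$ independent of $L$. The lemma follows by taking $L$ equal to this
$M$, since $\theta(x^0)\le2\theta_1(d(x^1)/\rho)^L$.

(2) \emph{A mean value inequality.} For $P_x\ne0$ and $\sigma\in\C^*$ put
$$\xi=\frac{x-x^1}{\rho_1},\qquad y_j=\frac{D^jP(x)\,r^j}{j!\,\sigma}.$$
Some $y_j$ with $j<N_0$ is nonzero by Lemma~\ref{basic}(2). So
$(\xi,y_0,\dots,y_{N_0})$ identifies the set of these pairs $(x,\sigma)$ with
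a smooth Zariski open part of an affine variety of dimension $m=k+1$. Let $p$
correspond to $(x^1,\mu(P_{x^1},r))$, and let $Y$ be the intersection of the
variety with the unit ball centered at $p$. On $Y$ we have
$\mu(P_x,r)\le2|\sigma|$, and so by (\ref{maxterm})
\begin{equation}\label{decay}
|y_j|\le2\min(1,K^{N-j})\qquad\text{for all }j\ge0.
\end{equation}
The function $h=F/\sigma$ satisfies $|h|\le8\theta_1$ and $|h(p)|=\theta_1$.
Let $E\subset Y$ be the set where $|\sigma|\le\epsilon$. By (F3),
$$\theta_1^2\pi^m/m!\le64\,\theta_1^2\vol(E)+\epsilon^{-2}\vol(Y).$$
Hence (\ref{center}) follows once we show that $\vol(Y)\le B$, and that
$\vol(E)\le1/(128\,m!)$ for $\epsilon=(r\rho_1e^{-N})^M$ with a suitable $M$.

(3) \emph{High coefficients.} For a set $I$ of $m$ of the functions
$\xi_i$, $y_j$ $(j\ge0)$, let $\omega_I$ be the exterior product of their
differentials. Let $j(I)$ be the largest $j$ with $y_j\in I$. Write
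$\|\cdot\|_E$ for the $L^2$ norm of a holomorphic $m$-form on $E$, so that
$\|\omega_I\|_E^2$ is the volume, with multiplicities, of the projection of $E$ to the
coordinates $I$. By Wirtinger's formula
$\vol(E)\le\sum_I\|\omega_I\|_E^2$, and likewise for $Y$. By Bezout's theorem
and (\ref{decay}),
$$\|\omega_I\|_Y^2\le(4\pi)^m\big(2^{O(s)}+j(I)\big)^m\min(1,K^{2(N-j(I))}).$$
Call $I$ \emph{high} if $j(I)>2N$, and \emph{low} otherwise. There are at most
$(k+j+1)^m$ sets with $j(I)=j$. So if $K$ exceeds a suitable $B$, then
\begin{equation}\label{tail}
\sum_{I\text{ high}}j(I)^{m^2}\|\omega_I\|_Y\le K^{-N/2}.
\end{equation}
There are at most $B$ low sets, and $\vol(Y)\le B$ follows.

(4) \emph{Passing to derivatives of order at most $k$.} Let $I$ be low. It
consists of some coordinates $\xi_{I'}$ and of $l\ge1$ coordinates $y_j$.
Take a point where $\omega_I\ne0$. As $v$ runs over the tangent vectors with
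$d\xi_{I'}(v)=0$, the polynomials $\sum_{j\le2N}dy_j(v)z^j$ form a space of
dimension $l$. The Wronskians $W_1,\dots,W_l$ of a basis have at most
$2Nm^2$ zeros together. Fix $2Nm^2+1$ equally spaced points filling $[0,1/2]$. One of
them, $z_0$, satisfies the assumptions of Lemma~\ref{wronskian} with
$\delta=1/B$. Thus the coefficients of a polynomial from our space depend on
its derivatives of orders $0,\dots,l-1$ at $z_0$ by a linear map of norm at most
$B^N$. Taking the determinant, we bound $\omega_I$ at our point by $B^N$ times
the form
$$d\xi_{I'}\wedge\bigwedge_{i<l}d\Big(\sum_{j\le2N}y_jz^j\Big)^{(i)}(z_0).$$
If the sum is extended over all $j$, its $i$-th derivative becomes
$r^iD^iP(x')/\sigma$, where $x'=\Phi_{rz_0}x$. The form changes by a
combination of high forms $\omega_J$ with coefficients at most
$m!\,j(J)^{m^2}$. Also, each $dx_i$ is a combination of the $dx'_j$ with
bounded coefficients. With (\ref{tail}) we get
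\begin{equation}\label{low}
\|\omega_I\|_E\le B_1^N\Big(K^{-N/2}+\rho_1^{-k}\max_{z_0,\zeta}
\|d\zeta_1\wedge\dots\wedge d\zeta_m\|_E\Big).
\end{equation}
Here the $\zeta_i$ are chosen among the $x'_j$ and the $D^jP(x')/\sigma$,
$j\le k$, and $B_1$ does not depend on $K$.

(5) \emph{The set $E$ is thin.} On $Y$ we have $|\zeta|\le R=Br^{-m}$. By
Lemma~\ref{relation}(2), on $E$
$$|H(0,\zeta)|\le\epsilon\,e^MR^M.$$
A nonzero integer polynomial of degree at most $d$ is less than $\eta^m<1$ on
a subset of $\{|\zeta|\le R\}$ of volume at most $md(\pi R^2)^m\eta^{2/d}$.
Indeed, a polynomial in one variable is less than $\eta$ times its leading
coefficient only within $\eta^{1/d}$ of its roots, and one applies induction
to the leading coefficient. The map $\zeta$ has at most $B$ nondegenerate
preimages of a point. Hence
$$\|d\zeta_1\wedge\dots\wedge d\zeta_m\|_E^2\le
BR^{2m}(\epsilon\,e^MR^M)^{1/M}.$$
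We first choose $K\le B$ large enough, and then
$\epsilon=(r\rho_1e^{-N})^M$ with $M$ large enough. Then (\ref{tail}) and
(\ref{low}) give $\vol(E)\le1/(128\,m!)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{division}]
By Lemma~\ref{basic}(2), $\nu(P_x,1/B)\le N_0$ for $|x|\le4$. Put
$q=\lceil\log_2N_0\rceil+1$ and $\rho=1/q$. Suppose that $\nu(P_x,Kr)\le N$
for $|x|\le b$, where $b\le4$. Let $|x^0|\le b-\rho$, $P_{x^0}\neq 0$ and
$j=\nu(P_{x^0},r)$. By Cauchy's estimate Lemma~\ref{key} applies to
$F=e^{-M}D^jP/j!$, and it gives
$$j\log(1/r)\le M+M_0\big(N+\log(1/r)+\log q\big).$$
If $\log(1/r)$ exceeds a suitable $M$, this implies $j\le N/2+3M_0$. So
dividing the radius by $K$ almost halves the bound on the index. We start
from a radius $e^{-M}$ and repeat this $q$ times. We get
$\nu(P_x,r)\le6M_0+1$ for $|x|\le3$ and some $r\ge e^{-M}$. Put
$r_0=r/(100K)$. Then (1) holds, and (2) follows from Lemma~\ref{key}.
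\end{proof}

By (\ref{maxterm}) the theorem remains true for any smaller
$r_0\ge e^{-M}$. So we use one $r_0$ for the three small polynomials which occur
below. The restriction $|u|\le1$ is harmless. Writing the gates as fractions
with monomial denominators, we find a small polynomial
$\hat G(u,w)=w^\beta G(u_1/w_1,\dots,u_t/w_t)$. Any point of $(\C^*)^t$ is of
the form $u/w$ with $|u|,|w|\le1$, and the factor $w^\beta$ is constant
along the flow.

\begin{definition}
A \emph{grading} is a subspace $\Lambda\subset\R^t$ spanned by elements of
$A-A$. Its \emph{classes} are the classes of $A$ modulo $\Lambda$. For a
class $\gamma$, $G_\gamma$ is the sum of the terms of $G$ with exponents in
$\gamma$. For $b\perp\Lambda$ we denote by $\gamma\cdot b$ the common value
of $\alpha\cdot b$, $\alpha\in\gamma$.
\end{definition}

Cramer's rule gives two remarks. There is $n\in\Z^t$, $|n|\le B$, such that
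an element $\chi\in A-A$ lies in $\Lambda$ iff $\chi\cdot n=0$. And if
$\Lambda$ is spanned by elements $\chi\in A-A$ with $|\chi\cdot a|\le\theta$,
then the orthogonal projection of $a$ to $\Lambda$ has norm at most
$B\theta$.

\begin{corollary}\label{remez}
Let $u\in(\C^*)^t$, $a\in\R^t$, $|a|\le1$. Let $g(z)$ be $G(ue^{az})$ or
$(\partial_vG)(ue^{az})$, where $v\in\C^t$. Then
\begin{enumerate}
\item $\nu(g,100r_0)\le M$;
\item $\mu(g(iy+\cdot),r_0)\le(2+|y|)^M\mu(g,r_0)$ for all real $y$;
\item if $g(z)=G(ue^{az})$, $\Lambda$ is a grading, $0<\theta\le1$ and
$|\chi\cdot a|\ge\theta$ for all $\chi\in(A-A)\setminus\Lambda$, then
$|G_\gamma(u)|\le(2/\theta)^M\mu(g,r_0)$ for every class $\gamma$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{division} to $P=\hat G$ or $P=\partial_v\hat G$, where $v$
is among the parameters and $|v|\le1$. This gives (1).

For (2) take $\rho=1/(1+|y|)$. Let $F$ be $e^{-M}$ times a Taylor coefficient
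of $P_x$ at $iy$. Then $|F|\le1$ on the ball, because the frequencies at
its center are real. The constant $c$ exists because $P_x$ solves a monic linear
differential equation of order at most $N_0$ with bounded coefficients.

For (3) take $\rho=2^{-s-2}\theta$ and $F=e^{-M}\hat G_\gamma$. On the closed ball
the frequencies $\alpha\cdot a$ from different classes stay distinct. Hence
$\hat G_\gamma=Q(D)\hat G$ for an interpolation polynomial $Q$ with bounded
degree and coefficients, and again $c$ exists.
\end{proof}

Part (2) is an inequality of Tur\'an's type (cf.\ \cite{Na}). In the classical
one the exponent is the number of terms, which here can be $2^{\Omega(s^2)}$.

\section{Dominant classes}\label{s-dominant}
Any vertex of the Newton polytope of $G$ gives a term which dominates the
others at some point. After a substitution other terms can do so too.

\begin{example}
Let $G=u_1-u_2+u_1u_2+u_1^3-u_2^3$, and let $\Lambda$ be spanned by $(1,-1)$.
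For $u_1=u_2$ the only nonzero $G_\gamma$ is $u_1u_2$, although $(1,1)$ is an
interior point of the Newton polygon.
\end{example}

\begin{theorem}\label{dominant}
There are a set $S\subset A$ with $|S|\le M$ and a number $M_1$ with the
following property. Let $\gamma$ be a class of any grading, and let
$u\in(\C^*)^t$. If $G_\gamma(u)\ne0$ and
$|G_\gamma(u)|\ge e^{M_1}|G_{\gamma'}(u)|$ for all $\gamma'\ne\gamma$, then
$\gamma$ meets $S$.
\end{theorem}
\begin{proof}
Let $\lambda$ be one more parameter, and let $P=(D-\lambda)\hat G$. Let
$\ga\subset\C[x]$ be the ideal generated by all $D^jP$. Put
$y_j=D^jP/\sigma$, and let $\mathcal R$ be the normalization of the finitely
generated algebra $\C[x,\sigma,y_0,y_1,\dots]$. We let $\gp$ run over the
minimal primes of $\sigma\mathcal R$, and denote their valuations by $v_\gp$.

(1) We claim that $\sum_\gp v_\gp(\sigma)\le M$. Put $D\sigma=0$, so that
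$Dy_j=y_{j+1}$. In characteristic zero a derivation preserves the
normalization and the minimal primes of a stable ideal \cite{Se}. So $D$ acts
on the residue field of $\gp$. This field has transcendence degree $k$ and is
algebraic over the subfield generated by $x$ and all $y_j$.

If in this field $y_j$ is algebraic over $\C(x,y_0,\dots,y_{j-1})$, then by
differentiation so are all later $y_i$. Hence there are
$\zeta_1,\dots,\zeta_k$ among $x_1,\dots,x_k,y_0,\dots,y_{k-1}$ which are
algebraically independent modulo $\gp$. Then $v_\gp$ extends the $\sigma$-adic
valuation of $\C(\zeta,\sigma)$ with ramification index $v_\gp(\sigma)$. For
a fixed $\zeta$ the sum of these indices is at most
$[\C(x,\sigma):\C(\zeta,\sigma)]$. By Lemma~\ref{relation}(1) and Bezout's
theorem, with the gates as extra unknowns, this degree is at most $M$. There are
at most $4^k$ choices of $\zeta$, and the claim follows.

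(2) We have $\prod_{\alpha\in A}(D-\alpha\cdot a)\hat G=0$ and
$D^j\hat G\equiv\lambda^j\hat G$ modulo $\ga$. Therefore
$\hat G\prod_{\alpha\in A}(\lambda-\alpha\cdot a)\in\ga\subset\sigma\mathcal R$.
So for each $\gp$ with $v_\gp(\hat G)<v_\gp(\sigma)$ there is
$\alpha_\gp\in A$ with $v_\gp(\lambda-\alpha_\gp\cdot a)\ge1$. Let $S$ be the set
of these $\alpha_\gp$. Taking the product over the same primes, put
$$F=\hat G\prod_\gp(\lambda-\alpha_\gp\cdot a)^{v_\gp(\sigma)}.$$
Then $F/\sigma\in\mathcal R$. Substituting $\sigma=\mu(P_x,r_0)$ into an
equation of integral dependence, we see that $|F|\le c\,\mu(P_x,r_0)$ for
$|x|\le2$. By (1), $|F|\le e^M$ there. Theorem~\ref{division} now gives
$|F(x)|\le e^M\mu(P_x,r_0)$ for $|x|\le1$.

(3) Let the grading be given by $n\in\Z^t$, $|n|\le B$. Take $a=n/B$ and
$\lambda=\gamma\cdot a$, with $B$ so large that $|a|\le2^{-s}$. If $\gamma$
misses $S$, then all $|\lambda-\alpha_\gp\cdot a|\ge1/B$. The class $\gamma$
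does not contribute to $P_x$. So we get
$|G(u)|\le e^M\sum_{\gamma'\ne\gamma}|G_{\gamma'}(u)|$, which contradicts the
assumption if $M_1$ is large enough.
\end{proof}

\begin{corollary}\label{tropical}
Let nonzero polynomials $F_1,\dots,F_k$ in $X_1,\dots,X_n$ over the field of
Hahn series in $T$ be computed by circuits of size $s$ from monomials
$cT^eX^\beta$, $c\in\C^*$. Then the tropicalization of each $F_i$ is the
minimum of at most $s^{O(s)}$ tropical monomials. The prevariety defined by
these tropicalizations has at most $(k\,s^{O(s)})^n$ connected components.
\end{corollary}
\begin{proof}
The terms of $F_i$ in the variables $T,X$ correspond to classes of a grading.
A vertex of the Newton polytope in $\R^{n+1}$ gives a term which exceeds the others by
any given factor at some positive point $(T,X)$. So there are at most $M$
vertices. As in \cite{DG}, the prevariety is then a union of faces of an
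arrangement of $kM^2$ hyperplanes.
\end{proof}

\section{Slopes in the absence of a dominant class}\label{s-slopes}
Theorem~\ref{dominant} does not exclude a long chain of roots so close to each
other that no term dominates between them. To deal with this, fix a
grading $\Lambda$ and put
$$\Psi(u)=\tfrac12\log\sum_\gamma|G_\gamma(u)|^2.$$
For real $b\perp\Lambda$ the function $\Psi(ue^b)$ is convex in $b$. We show
that where it is almost linear, its slope is close to a slope coming from $S$.

\begin{theorem}\label{slopes}
Let $\Psi(u)>-\infty$, let $b\perp\Lambda$ be real, and put
$$\kappa=\tfrac12\big(\Psi(ue^b)-\Psi(ue^{-b})\big),\qquad
\Delta=\Psi(ue^b)+\Psi(ue^{-b})-2\Psi(u).$$
Then $|\alpha\cdot b-\kappa|\le M(1+\Delta)$ for some $\alpha\in S$.
\end{theorem}

If there is only one class, this is clear. Otherwise let $\Lambda$ be given by
$n\in\Z^t$, $0<|n|\le B$. In this section $x$ and $y$ are points of
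$(\C^*)^t$. Put
$$G^\pm(x)=G(xe^{\pm b})e^{-\Psi(ue^{\pm b})},\qquad
G^0(x)=G(x)e^{-\Psi(u)-\Delta/2}.$$
Then $G^\pm_\gamma=e^{\pm(\gamma\cdot b-\kappa)}G^0_\gamma$. Let $\phi$ be the
vector of all $G^+_\gamma$ and $G^-_\gamma$, and let $\phi^0$ be the vector of
all $G^0_\gamma$. We have $\|\phi(u)\|=\sqrt2$,
$\|\phi^0(u)\|=e^{-\Delta/2}$ and
$\|\phi^0(x)-\phi^0(y)\|\le\|\phi(x)-\phi(y)\|$. By Parseval's identity
$\|\phi(x)\|^2$ is the mean of $\sum_\pm|G^\pm(xe^{i\tau n})|^2$ over
$\tau\in[0,2\pi]$. The same holds after applying $\partial_v$.

We first find a direction $v$ in which the cancellation is not destroyed to
the first order.

\begin{lemma}\label{direction}
There is $B_2$ such that for every $x$ with $\|\phi(x)\|\le3$ one can find
$v\in\Z^t$, $0<|v|\le B_2$, and $d_1,\dots,d_q\in\R^t$, $q\le t$,
$|d_i|\le2$, with the following properties:
\begin{itemize}
\item $\|\partial_v\phi(x)\|\le e^M$;
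\item if $\chi\in A-A$ and $\chi\cdot v=0$, then $\chi\cdot n=0$ and all
$\chi\cdot d_i=0$;
\item if $\chi\in A-A$ and $\chi\cdot n\ne0$, then
$\max_i|\chi\cdot d_i|\ge1/M$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider the seminorm $N(v)=\|\partial_v\phi(x)\|$ on $\C^t$. For each sign,
the functions $\tau\mapsto\partial_vG^\pm(xe^{i\tau n})$ form a space of
dimension at most $t$. They, and the Wronskians of a basis, are trigonometric
polynomials of degree at most $B$. So Lemma~\ref{wronskian} applies with
$\delta=1/B$ at all $\tau$ from a set $E\subset[0,2\pi]$ of measure at least
$\pi$. By Corollary~\ref{remez}(1),(2) with $a=n/|n|$, the maximum of such a
function on the real line is at most $e^M$ times its supremum on the disc of
radius $\delta$ around $\tau$. Hence for $\tau\in E$ the point $y=xe^{i\tau n}$
satisfies, with suitable $M$ and $B$,
\begin{equation}\label{fibre}
\begin{gathered}
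N(v)^2\le e^M\sum_{\pm}\sum_{j<t}|\partial_v\partial_n^jG^\pm(y)|^2
\quad\text{for all }v\in\C^t,\\
|\partial_n^jG^\pm(y)|\le B\quad(j<t),\qquad |y_i|=|x_i|\quad(i\le t).
\end{gathered}
\end{equation}

Cut the set of all solutions $y$ of (\ref{fibre}) into $4^t$ parts, according
to the closed quadrants containing $y_1,\dots,y_t$. The first condition says
that a Hermitian matrix is positive semidefinite, which is expressed by the signs of the
coefficients of its characteristic polynomial. Take the real and imaginary
parts of the gates of $G^\pm$ as extra variables. As in
Lemma~\ref{relation}(1), all degrees become $s^{O(1)}$, so (F1) applies. Hence
there is $E'\subset E$ of measure at least $1/M$ such that the points
$xe^{i\tau n}$, $\tau\in E'$, lie in one component of one part.

Fix $\tau_0\in E'$. For $\tau\in E'$ join $xe^{i\tau_0n}$ to $xe^{i\tau n}$ by
a path as in (F1). Let $d(\tau)\in\R^t$ be the increment of $\arg y$ along it.
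Then $|d(\tau)|\le\pi/2$, and
$$m(\tau)=\frac{(\tau-\tau_0)n-d(\tau)}{2\pi}\in\Z^t.$$
Apply (\ref{fibre}) to the velocity of $\arg y$ and integrate. We see that
$N(d(\tau))$ is at most $e^M$ times the total variation of the functions
$\partial_n^jG^\pm$ along the path. Their real and imaginary parts are bounded
by $B$ and have at most $B$ intervals of monotonicity. Thus
$N(d(\tau))\le e^M$. Since $N(n)\le B$, also $N(m(\tau))\le e^M$.

Let $V$ be the span of $n$ and all $m(\tau)$. It contains all $d(\tau)$. Choose
a basis of $V$ among these integer vectors, whose norms are at most $|n|+1$. Some
combination $v$ of the basis with integer coefficients at most $B$ is not
orthogonal to any $\chi\in(A-A)\setminus V^\perp$. Choose a basis
$d_1,\dots,d_q$ of the span of the vectors $d(\tau)$ among these vectors, with volume
at least half of the supremum. The first two properties hold.

Every $d(\tau)$ is a combination of the $d_i$ with coefficients at most $2$.
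Modulo $2\pi$ we have $\chi\cdot d(\tau)=(\tau-\tau_0)\chi\cdot n$. For
$\chi\cdot n\ne0$ this map of the circle preserves the measure, so
$|\chi\cdot d(\tau)|\ge1/M$ for some $\tau\in E'$. This gives the third
property.
\end{proof}

Next we move $u$ to a point at which the first order is enough.

\begin{lemma}\label{straight}
There is $x$ with $\|\phi(x)\|\le3$ and $\|\phi^0(x)\|\ge e^{-\Delta/2}/3$,
such that the vector $v$ from Lemma~\ref{direction} satisfies
$|G^\pm(xe^{i\tau v})|\le e^{M(1+\Delta)}$ for all real $\tau$.
\end{lemma}
\begin{proof}
For $\theta\in[2,3]$ consider the compact set
$$T_\theta=\{x:\ \theta^{-1}\le|x_i/u_i|\le\theta,\ \|\phi(x)\|\le\theta,\
\theta\|\phi^0(x)\|\ge e^{-\Delta/2}\},$$
which contains $u$. Let $W(x)=\prod_v(1+\|\partial_v\phi(x)\|^2)$, the product
being over all $v\in\Z^t$ with $|v|\le B_2$. This is a real polynomial of degree at
most $B$. The function $w(\theta)=\max_{T_\theta}W\ge1$ is nondecreasing. By
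(F2) it satisfies a nontrivial equation $\sum_jQ_j(\theta)w^j=0$ of degree at
most $B$.

On some interval of length $1/B$, away from the complex roots of the $Q_j$, each
nonzero $|Q_j|$ changes at most by a factor $2$. The two largest terms of the
equation differ at most by a factor $B$. So on this interval the values of $\log w$
are covered by $B$ unit segments. By monotonicity there are $\eta=1/B$ and $\theta\in[2,3-\eta]$
with $w(\theta+\eta)\le e\,w(\theta)$. Let $x$ maximize $W$ on
$T_\theta$.

Take $v$ from Lemma~\ref{direction} and put $x(z)=xe^{zv/|v|}$. Let
$\ell\le\min(r_0,\eta/10)$ be the largest radius such that
$$\|\phi(x(z))-\phi(x)\|\le\eta e^{-\Delta/2}/9\qquad\text{for }|z|\le\ell.$$
For these $z$ we have $x(z)\in T_{\theta+\eta}$, and so
$\log W(x(z))\le\log W(x)+1$. The logarithm of each factor of $W$ is
subharmonic in $z$. Hence the mean of each of these logarithms over the circle $|z|=\ell$
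exceeds its value at the center by at most $1$. In particular, the mean of
$\log\|\partial_v\phi(x(z))\|$ is at most $M$.

So for each function $g(z)=G^\pm(x(z)e^{i\tau n})$ the mean of $\log|g'|$ over
the circle is at most $M$. By Corollary~\ref{remez}(1) and
Lemma~\ref{basic}(1), $|g'|\le e^M$ for $|z|\le\ell$. By Parseval's identity
the derivative of $\phi(x(z))$ has the same bound. The choice of $\ell$ now
gives $\ell\ge e^{-M(1+\Delta)}$. Since $\mu(g,\ell)\le B$, we get
$\mu(g,r_0)\le e^{M(1+\Delta)}$ from (\ref{maxterm}). It remains to apply
Corollary~\ref{remez}(2) on one period of $g$, whose length is $2\pi|v|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slopes}]
Take $x,v,d_1,\dots,d_q$ from the two lemmas. Split $A$ into blocks $\beta$
according to the value of $\alpha\cdot v$. Each block lies in one class, and
the numbers $\beta\cdot b$ and $\beta\cdot d_i$ are well defined. Let $c_\beta$ be
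the sum of the terms of $G^0(x)$ with exponents in $\beta$. The numbers
$c_\beta e^{\pm(\beta\cdot b-\kappa)}$ are the Fourier coefficients of
$G^\pm(xe^{i\tau v})$. Therefore
\begin{equation}\label{blocks}
|c_\beta|\,e^{|\beta\cdot b-\kappa|}\le e^{M(1+\Delta)},\qquad
\max_\beta|c_\beta|\ge e^{-\Delta/2}/B.
\end{equation}

We now make one class dominant. For $w=\sum\theta_id_i$ consider the tropical
polynomial
$$h(w)=\max_\beta\,(\log|c_\beta|+\beta\cdot w).$$
It is convex, and its slopes in each $\theta_i$ are at most $2^{s+1}$ in absolute value. So the
mean of $h(w+Ld_i)+h(w-Ld_i)-2h(w)$ over $\theta\in[0,L']^q$ is at most
$2^{s+2}L^2/L'$. For $L'=2^{s+2}tL^2$ there is a point $w$ of this cube at
which all $q$ second differences are at most $1$.

Let $\beta$ attain the maximum at $w$, and let $\gamma\supset\beta$ be its class. Let
$\beta'$ be a block outside $\gamma$ whose term at $w$ equals $h(w)-\epsilon$.
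The $i$-th second difference is at least
$L|\beta\cdot d_i-\beta'\cdot d_i|-\epsilon$, so $\epsilon\ge L/M-1$. We choose
$L=s^{O(s)}$ so large that this exceeds $M_1+\log|A|$. By Parseval's identity
$|G^0_\gamma(xe^{w+i\tau v})|\ge e^{h(w)}$ for some real $\tau$. At this point
Theorem~\ref{dominant} applies, so $\gamma$ contains some $\alpha\in S$.

Finally, $|w|\le M$ implies $|c_\beta|\ge e^{-M}\max_{\beta'}|c_{\beta'}|$. Since
$\alpha\cdot b=\beta\cdot b$, the theorem follows from (\ref{blocks}).
\end{proof}

\section{Estimating the number of roots in a bounded range}\label{s-bounded}
\begin{theorem}\label{bounded}
Fix $R=2^{s^{O(1)}}$. If $a\in\R^t$, $|a|\le1$ and $f(z)=G(ue^{az})$ is not
identically zero, then $f$ has at most $M$ zeros, counted with multiplicities, in the
rectangle $|\operatorname{Re}z|\le R$, $|\operatorname{Im}z|\le1$.
\end{theorem}
\begin{proof}
We can assume that $R$ is a power of $2$.

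(1) We first compare $f$ with a convex function. Put $T=C|A|^3R$ with a large
constant $C$. Let $\Lambda$ be spanned by the $\chi\in A-A$ with
$|\chi\cdot a|\le\theta$. Write $a=a'+a''$ with $a'\perp\Lambda$ and
$a''\in\Lambda$. We choose $\theta=1/B$ so small that
$|a''|\le1/(200\cdot2^s|A|T)$. Then
$$f(z)=\sum_\gamma e^{(\gamma\cdot a')z}g_\gamma(z),\qquad
g_\gamma(z)=G_\gamma(ue^{a''z}).$$
Lemma~\ref{basic} applies to each nonzero $g_\gamma$ with $r=T$ and $N=|A|$.
Choose $y_0\in[0,T]$ such that $iy_0$ is at distance $\Omega(T/|A|^2)$ from
all the zeros $z_i$ given by the lemma. For $|z-iy_0|\le10R$ we have
$|g_\gamma'/g_\gamma|=O(|A|^3/T)$. So each $\log|g_\gamma|$ changes by at most
$1$ in this disc.

Put $h(x)=\Psi(ue^{iay_0}e^{a'x})$ for real $x$. This function is convex, with
slopes at most $2^{s+1}$ in absolute value. We claim that
\begin{equation}\label{convex}
\big|\log\mu(f(z+\cdot),r_0)-h(\operatorname{Re}z)\big|\le M
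\quad\text{for }|\operatorname{Re}z|,|\operatorname{Im}z|\le9R.
\end{equation}
On the line $\operatorname{Im}z=y_0$ the upper bound for $\mu$ follows from the
triangle inequality, and the lower bound from Corollary~\ref{remez}(3). By
Corollary~\ref{remez}(2), a vertical shift of length at most $B$ changes
$\log\mu$ by at most $M$. This proves (\ref{convex}).

(2) For $I=[x-\delta,x+\delta]\subset[-R,R]$ with $\delta\ge1$ consider the
interval
$$J(I)=[\,h(x)-h(x-8\delta),\ h(x+8\delta)-h(x)\,].$$
Let $\kappa(I)$ be its center and $\Delta(I)$ its length. By (\ref{convex})
and convexity, the function $f(z)e^{-h(x)-\kappa(I)(z-x)/(8\delta)}$ is at most
$e^{M+\Delta(I)}$ in absolute value for $|z-x|\le8\delta$. It is at least $e^{-M}$ at some point
with $|z-x|\le r_0$. By Jensen's formula $f$ has $O(M+\Delta(I))$ zeros with
$\operatorname{Re}z\in I$ and $|\operatorname{Im}z|\le1$.

(3) Starting from $[-R,R]$, bisect every interval with $\Delta(I)>1$ and
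$\delta>1$. The final intervals have $\Delta(I)\le2^{s+5}$, so each of them
accounts for at most $M$ zeros. There are $\log_2R$ possible lengths of bisected
intervals. So it suffices to show that at most $M$ intervals of a given length
$2\delta$ are bisected.

Divide them into four families, so that the centers within a family differ by
multiples of $8\delta$. By convexity the intervals $J(I)$ of one family have
disjoint interiors. Apply Theorem~\ref{slopes} with $b=8\delta a'$. It shows
that $J(I)$ lies within distance $M\Delta(I)$ of one of the $|S|$ points
$\alpha\cdot b$, $\alpha\in S$. Hence $O(M|S|)$ of these intervals have length between $2^j$
and $2^{j+1}$. As $1<\Delta(I)\le B$, only $\log_2 B$ values of $j$ occur.
\end{proof}

\section{Lower bounds on the number of real roots}\label{s-lower}
The following classical example shows that (\ref{main-bound}) can be improved
at most by the factor $\log s$ in the exponent.

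\begin{example}
Put $p_0=X$ and $p_{j+1}=p_j^2-2$. Then $p_j(2\cos\tau)=2\cos(2^j\tau)$. So $p_j$
has $2^j$ real roots, and it has a circuit of size $2j+3$.
\end{example}

On the other hand, (\ref{main-bound}) cannot be seen from the signs of the
coefficients.

\begin{example}
Let $d=2^t$ and $G=(1-u_1+u_2+\dots+u_t)^d$, so that $s=3t+1$. Substitute
$u_i=X^{(d+1)^{i-1}}$. The terms with exponents $\alpha$ and
$\alpha+(1,0,\dots,0)$ become neighbors and have opposite signs. So the number
of changes of sign is at least $\binom{d+t-1}{t}=2^{\Omega(s^2)}$.
\end{example}

\section{Separation of scales}\label{s-scales}
It remains to pass from a bounded range to the whole line. There can be up to
$t$ essentially different scales of frequencies. Since the one set $S$ serves
all of them, their contributions are added and not multiplied.

\begin{theorem}\label{main}
Let $G$ be computed by a circuit of size $s\ge2$, and let $u\in\C^t$,
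$a\in\R^t$. If $f(z)=G(ue^{az})$ is not identically zero, then it has at most
$s^{O(s)}$ real zeros, counted with multiplicities.
\end{theorem}
\begin{proof}
Zero inputs can be replaced by the gate $1-1$. So we assume $u\in(\C^*)^t$ and
$a\ne0$.

(1) \emph{The scales.} Put $\Lambda_0=\R^t$ and $a^0=a$. Suppose that
$\Lambda_{j-1}$ is defined and that the projection $a^{j-1}$ of $a$ to it is
nonzero. Consider the spans of the sets
$$\{\chi\in(A-A)\cap\Lambda_{j-1}:\ |\chi\cdot a|\le\theta\}$$
for $\theta=|a^{j-1}|H^{-i}$, $1\le i\le t+2$. Two consecutive spans coincide.
Let $\Lambda_j$ be this span, $\theta_j$ the larger of the two values of
$\theta$, and $a^j$ the projection of $a$ to $\Lambda_j$. For any prescribed
$B_3>1$ we can choose $H\le B$ so that
$$B_3|a^j|\le\theta_j\le|a^{j-1}|\le B\theta_j.$$
The numbers $\theta_j$ decrease, so $|\chi\cdot a|>\theta_j$ for all
$\chi\in(A-A)\setminus\Lambda_j$. The spaces $\Lambda_j$ strictly decrease, so
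$a^p=0$ for some $p\le t$.

(2) \emph{Intervals of dominance.} Fix $j\ge1$ and rescale $z$ so that
$\theta_j=1$. For the classes of $\Lambda_j$ write
$$f(z)=\sum_\gamma e^{\lambda_\gamma z}g_\gamma(z),\qquad
\lambda_\gamma=\gamma\cdot(a-a^j),\qquad g_\gamma(z)=G_\gamma(ue^{a^jz}),$$
and discard the classes with $g_\gamma\equiv0$. For large $B_3$ we have
$|\lambda_\gamma-\lambda_{\gamma'}|\ge1/2$ for $\gamma\neq\gamma'$. Put
$m_\gamma(x)=\mu(g_\gamma(x+\cdot),1)$ and $R=B_3/(2^{s+1}|A|)$. By
Lemma~\ref{basic}(2) and (\ref{maxterm}), a shift of $x$ by at most $R/4$
changes $\log m_\gamma$ by at most $|A|\log R+1$. We fix $B_3$ so large that
$R\ge100$ and
\begin{equation}\label{slow}
|\log m_\gamma(x)-\log m_\gamma(x')|\le|x-x'|/16+B.
\end{equation}

Let $l_\gamma(x)=\lambda_\gamma x+\log m_\gamma(x)$. By (\ref{slow}), for each
pair of classes we can choose a point $x_{\gamma\gamma'}$ where
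$l_\gamma=l_{\gamma'}$. Let $K\le B$ be large enough for the estimates below. Let
$J_\gamma$ be the closed interval of all $x$ such that
$x\ge x_{\gamma\gamma'}+K$ whenever $\lambda_{\gamma'}<\lambda_\gamma$, and
$x\le x_{\gamma\gamma'}-K$ whenever $\lambda_{\gamma'}>\lambda_\gamma$. For
$x\in J_\gamma$ and $\gamma'\ne\gamma$, (\ref{slow}) gives
\begin{equation}\label{gap}
l_\gamma(x)-l_{\gamma'}(x)\ge\tfrac12|\lambda_\gamma-\lambda_{\gamma'}|\,
\big(K+\operatorname{dist}(x,\partial J_\gamma)\big).
\end{equation}
For $|z-x|\le5$ we have $|g_{\gamma'}(z)|\le e^{O(|A|)}m_{\gamma'}(x)$. Hence
\begin{equation}\label{approx}
\sum_{\gamma'\ne\gamma}\big|e^{(\lambda_{\gamma'}-\lambda_\gamma)z}
g_{\gamma'}(z)\big|\le e^{-K/10}m_\gamma(x).
\end{equation}
At some $z$ with $|z-x|\le1$ we have $|g_\gamma(z)|\ge m_\gamma(x)$. We take
$K\ge10M_1$. Then by Theorem~\ref{dominant} the interval $J_\gamma$ is empty unless $\gamma$
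meets $S$.

A point at distance at least $K$ from all $x_{\gamma\gamma'}$ lies in the
$J_\gamma$ for which $l_\gamma$ is largest there. So the complement of the
intervals $J_\gamma$ consists of at most $|S|+1$ intervals, which we call the
\emph{gaps of level $j$}. In the original variable their lengths are at most
$2K|A|^2/\theta_j\le B/|a^{j-1}|$.

(3) \emph{Freezing the fast variables.} We keep the notation of (2). If $j=p$,
the $g_\gamma$ are constant, and by (\ref{approx}) $f$ has no zeros in
$J_\gamma$. Let $j<p$, and let $I\subset J_\gamma$ be a closed interval of length
at most $B/|a^j|$ with center $x_0$. We claim that $f$ has at most $M$ zeros in
$I$. Put
$$\tilde f(z)=G\big(ue^{(a-a^j)x_0}e^{a^jz}\big)
=\sum_{\gamma'}e^{\lambda_{\gamma'}x_0}g_{\gamma'}(z).$$
By (\ref{gap}), $l_\gamma(x_0)-l_{\gamma'}(x_0)\ge K/4+|I|/8$. By (\ref{slow}),
passing from $x_0$ to $x\in I$ changes $\log(m_\gamma/m_{\gamma'})$ by at most
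$|I|/16+B$. Together with (\ref{approx}) this shows that for $x\in I$ and
$|z-x|\le5$ both $f(z)e^{-\lambda_\gamma z}$ and
$\tilde f(z)e^{-\lambda_\gamma x_0}$ differ from $g_\gamma(z)$ by at most
$e^{-K/10}m_\gamma(x)$.

Surround the zeros of $g_\gamma$ by open discs of radius $c/|A|$, where $c$ is a small constant.
By Lemma~\ref{basic}, those components of their union which meet $I$ have diameter
less than $1$. By the same lemma, outside the discs
$|g_\gamma(z)|\ge e^{-O(|A|^2)}m_\gamma(x)>e^{-K/10}m_\gamma(x)$ for
$|z-x|\le5$. So the zeros of $f$ in $I$ lie in these components. By Rouch\'e's
theorem $f$ and $\tilde f$ have equally many zeros in each of them. Thus it is
enough to count the zeros of $\tilde f\not\equiv0$ within distance $1$ of $I$.
Since $|a^j|\le1$, Theorem~\ref{bounded} in the variable $|a^j|(z-x_0)$ proves
the claim. For $j=0$, with $\R$ as the only interval $J_\gamma$, the claim is
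Theorem~\ref{bounded} itself.

(4) Every real zero of $f$ lies in a gap of level $p$. Let $j\ge1$ be the first
level at which it lies in a gap. Then it lies in the intersection of this gap
with an interval $J_\gamma$ of level $j-1$. There are at most $t|S|(|S|+1)$ such
intersections, and by (3) each of them contains at most $M$ zeros.
\end{proof}

Substituting $X=\pm e^z$ we obtain (\ref{main-bound}).

\begin{corollary}\label{main-cor}
A nonzero real polynomial in $X$ computed by a circuit of size $s\ge2$ from
monomials $cX^a$ has at most $s^{O(s)}$ distinct real roots.
\end{corollary}

\begin{corollary}
To compute a nonzero polynomial with $N$ distinct real roots from arbitrary monomials
one needs $\Omega(\log N/\log\log N)$ arithmetic operations. This remains true
if divisions are allowed.
\end{corollary}
\begin{proof}
Computing numerators and denominators separately removes the divisions and
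multiplies the size by a constant. Apply Corollary~\ref{main-cor} to the last
numerator.
\end{proof}

\end{document}
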